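\documentclass[reqno,a4paper]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Rep}{\mathsf{R}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\SSupp}{\mathsf{SS}}
\newcommand{\dimv}{\underline{\dim}\,}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
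\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calU}{\mathcal{U}}
\DeclareMathOperator{\re}{Re}

\title[Quiver Grassmannians and the generalised Hodge conjecture]
{Quiver Grassmannians, canonical bases, and the generalised Hodge conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the generalised Hodge conjecture and the generalised Bloch conjecture
for the quiver Grassmannians of a very general representation of any acyclic
quiver. Both follow from a description of the elements of Lusztig's canonical
basis which occur in the cohomology of universal quiver Grassmannians, valid
in wild type. Namely, (1) the support of each such perverse sheaf is the
variety of representations having a subrepresentation of some given dimension
vector, and (2) its local system lies in the middle cohomology of the
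corresponding Grassmannians and contains a non-zero holomorphic form.
\end{abstract}

\maketitle

\emph{Quiver Grassmannians} are the projective varieties $\Gr_e(M)$
parametrising subrepresentations of dimension vector $e$ in a representation
$M$ of a quiver. Every projective variety is of this form \cite{Rei13}, so one
can only hope for a structure theory when $M$ is general. The varieties which
then occur are the general zero loci of sums of bundles
$\calU_i^\vee\otimes\calQ_j$ on products of Grassmannians. They range from Fano
varieties to varieties of general type.

We show that whenever a part of their cohomology is a Tate twist in the sense
of Hodge theory, there is a geometric reason: it comes from a smaller
Grassmannian \emph{of the same representation}.

Fix an acyclic quiver $Q$ and a dimension vector $d$. Let $\Rep$ be the space
of complex representations of dimension $d$, and let $Z_e\subset\Rep$ be the
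irreducible closed subset where $\Gr_e(M)\neq\emptyset$.

\begin{introtheorem}[= \ref{thm:GHC}, \ref{thm:Bloch}]\label{thm:A}
Let $M\in Z_e$ be very general, and put $Y=\Gr_e(M)$. For all $k,\kappa\geq0$
the following hold.
\begin{enumerate}
\item Every Hodge substructure of $H^k(Y,\Q)$ whose Hodge types $(p,q)$ all
satisfy $p,q\geq\kappa$ vanishes on the complement of a closed subvariety of
codimension at least $\kappa$.
\item If $H^{p,q}(Y)=0$ whenever $p\neq q$ and $p<\kappa$, then the cycle map
$\CH_i(Y)_\Q\to H_{2i}(Y,\Q)$ is injective for all $i<\kappa$.
\end{enumerate}
\end{introtheorem}

These are, for $Y$, the generalised Hodge conjecture in Grothendieck's form
\cite{Gro} (which contains the Hodge conjecture) and the generalised Bloch
conjecture as stated in \cite{Voi}.

Cerulli Irelli, Esposito, Franzen and Reineke \cite{CEFR} proved that the cycle
map of $\Gr_e(M)$ is an isomorphism when $M$ is rigid. In that case there is no
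transcendental cohomology. Voisin \cite{Voi} deduces the Bloch conjecture from
the Hodge conjecture for general complete intersections by spreading out
cycles, but there the geometric coniveau is a hypothesis. In our setting it was
known in special cases coming from determinantal varieties. For instance, take
the Kronecker quiver with $m$ arrows and $d=(p,p)$, with $p>m\geq3$. Then
$\Gr_{(1,p-1)}(M)$ is a Fano complete intersection in
$\PP^{p-1}\times\PP^{p-1}$. Its transcendental cohomology comes from a
determinantal hypersurface in $\PP^{m-1}$ (compare \cite{BBF}), and this
hypersurface is birational to $\Gr_{(1,m-1)}(M)$. To our knowledge, no result
was available for arbitrary $(Q,d,e)$.

\subsection*{Supports and local systems}

Let $\pi_e\colon X_e\to\Rep$ be the universal quiver Grassmannian. The variety
$X_e$ is smooth, and the simple perverse summands of
\[
  \calP_e\coloneqq R\pi_{e\ast}\Q[\dim X_e]
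\]
belong to the canonical basis of the quantum group attached to $Q$
\cite{Lus91}. The supports and local systems of canonical basis sheaves are
known for Dynkin quivers \cite{Lus90} and affine quivers \cite{Lus92,LL}. Fang
and Reineke \cite{FR} determined which supports occur for linear degenerations
of flag varieties. These works rest on the classification of representations,
which is unavailable in wild type. There, the singular support of $\calP_e$
also contains conormal varieties of discriminants, such as the locus where the
fibre acquires a node. We prove that no new supports arise in this way.

\begin{introtheorem}[= \ref{thm:support}]\label{thm:B}
Let $b$ be a simple perverse sheaf, some shift of which is a summand of
$\calP_e$. There is a dimension vector $a$ such that
$b\simeq\mathsf{IC}(Z_a,\calL)$, where $\calL$ is an absolutely irreducible
subvariation of the Hodge structures
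\[
  H^m(\Gr_a(M),\Q),\qquad m=\dim\Gr_a(M),\qquad M\in Z_a\ \text{general},
\]
and $\calL^{m,0}\neq0$.
\end{introtheorem}

Each $Z_a$ is the support of a summand of $\calP_a$. Hence, as $e$ varies, the
supports are exactly the varieties $Z_a$, that is, the products of two
representation spaces in Reineke's monoid \cite{Rei02}.

\subsection*{Holomorphic forms from torsion pairs}

Kashiwara and Saito \cite{KSa} attach to $b$ a component $\Lambda_b$ of its
singular support. Following Ringel \cite{Rin}, a point of $\Lambda_b$ is a
representation $M$ with a morphism $M\to\tau M$ to its Auslander--Reiten
translate. As for nilpotent Higgs bundles (see \cite{Boz}), we study such a
point through a kernel $K$ and an image $J$, which here satisfy
$J\subset K\subset M$.

The sheaf $b$ always occurs in $\calP_{\dimv K}$, but possibly with a Tate
twist or with smaller support. The main point of the paper is to replace $K$ by
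an intermediate subrepresentation $A$, cut out in $K/J$ by a numerical torsion
pair in the sense of \cite{BKT}. Two vanishing properties of $A$ let us write
down a holomorphic volume form on $X_{\dimv A}$ which does not vanish at
$(M,A)$. It is a product of two determinants in the style of Schofield's
semi-invariants. An intersection of Morse cycles moves $b$ from
$\calP_{\dimv K}$ to $\calP_{\dimv A}$, where this form has a non-zero
component in $b$. Torsion-freeness of the direct image of the canonical sheaf
then determines the support, as in the work of Koll\'ar \cite{Kol}.

\subsection*{Towards longer flags}

The whole canonical basis is obtained by allowing flags of arbitrary length in
place of a single subrepresentation. We do not know whether
Theorem~\ref{thm:B} extends to that setting. Thus it describes those elements
of the canonical basis which occur for Grassmannians, and the description of
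the remaining elements in wild type is not settled here.

\subsection*{Outline}

In \S\ref{sec:quivers} we collect the facts we need on general representations
and on singular supports. The subrepresentation $A$ and the volume form are
constructed in \S\ref{sec:covectors}. Theorem~\ref{thm:B} is proved in
\S\ref{sec:supports}, and Theorem~\ref{thm:A} in \S\ref{sec:cycles}.

\subsection*{Notation}

All varieties and representations are over $\C$. A property holds for a
\emph{general} (resp.\ \emph{very general}) point if it holds outside a finite
(resp.\ countable) union of proper closed subvarieties. Smooth projective
varieties are equidimensional but may be disconnected. We write $\hom$ and
$\operatorname{ext}$ for the dimensions of $\Hom$ and $\Ext^1$.

\section{Acyclic quivers: representations and perverse sheaves}
\label{sec:quivers}

Let $Q$ be a finite quiver without oriented cycles. Its vertices are denoted
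by $i$ and its arrows by $\alpha\colon s\alpha\to t\alpha$. Fix a graded vector
space $V=\bigoplus_iV_i$ of dimension vector $d$, and put
\[
  \Rep\coloneqq\bigoplus_\alpha\Hom(V_{s\alpha},V_{t\alpha}),\qquad
  G\coloneqq\prod_i\mathsf{GL}(V_i).
\]

\subsection{General representations}

For representations $S=(S_i,x_\alpha)$ and $T=(T_i,y_\alpha)$, the spaces
$\Hom(S,T)$ and $\Ext^1(S,T)$ are the kernel and cokernel of
\begin{equation}\label{eq:delta}
  \delta_{S,T}\colon\bigoplus_i\Hom(S_i,T_i)\longrightarrow
  \bigoplus_\alpha\Hom(S_{s\alpha},T_{t\alpha}),\qquad
  h\longmapsto(y_\alpha h_{s\alpha}-h_{t\alpha}x_\alpha).
\end{equation}
Higher extensions vanish, and the Euler form
$\langle S,T\rangle=\hom(S,T)-\operatorname{ext}(S,T)$ depends only on the
dimension vectors. We write $\epsilon_i$ for the dimension vector of the simple
representation at $i$.

\begin{theorem}[{\cite[Theorem~5.4]{Sch}}]\label{thm:schofield}
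For a general pair $(S,T)$ of representations with given dimension vectors,
\[
  \operatorname{ext}(S,T)=\max_{S'\subset S}\,-\langle S',T\rangle,
\]
where $S'$ runs over the subrepresentations of $S$.
\end{theorem}

\subsection{Covectors and the Auslander--Reiten translate}

The Auslander--Reiten functors form an adjoint pair $(\tau^{-},\tau)$, and
there are natural isomorphisms
\begin{equation}\label{eq:AR}
  \Ext^1(S,T)^\ast\simeq\Hom(T,\tau S)\simeq\Hom(\tau^-T,S).
\end{equation}
Suppose that $S=S'\oplus P$, where $P$ is projective and $S'$ has no non-zero
projective summand. Then $\tau S=\tau S'$, the counit identifies
$\tau^-\tau S$ with $S'$, and $\langle S',-\rangle=-\langle-,\tau S\rangle$.

By the trace pairing, an element of $\Ext^1(S,T)^\ast$ is a family of linear
maps $\varphi_\alpha\colon T_{t\alpha}\to S_{s\alpha}$ annihilating the image
of $\delta_{S,T}$. Let $\varphi^\sharp\colon T\to\tau S$ and
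$\varphi^\flat\colon\tau^-T\to S$ be the corresponding morphisms.

\begin{lemma}\label{lem:dictionary}
The kernel of $\varphi^\sharp$ is the largest subrepresentation of $T$ killed
by all $\varphi_\alpha$. The image of $\varphi^\flat$ is the smallest
subrepresentation of $S$ containing the images of all $\varphi_\alpha$.
\end{lemma}

\begin{proof}
By naturality of \eqref{eq:AR}, the morphism $\varphi^\sharp$ vanishes on
$T'\subset T$ if and only if $\varphi$ maps to zero in $\Ext^1(S,T')^\ast$.
This means that every $\varphi_\alpha$ vanishes on $T'$. The second assertion
is dual.
\end{proof}

We identify $\Rep^\ast$ with $\bigoplus_\alpha\Hom(V_{t\alpha},V_{s\alpha})$.
For $M=(V,x)$, a covector $\varphi\in\Rep^\ast$ lies in $\Ext^1(M,M)^\ast$ if
and only if the moment map
\[
  \mu(x,\varphi)\coloneqq\sum_\alpha
  (x_\alpha\varphi_\alpha-\varphi_\alpha x_\alpha)
\]
vanishes. In this case we put
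\[
  K(x,\varphi)\coloneqq\ker\varphi^\sharp\subset M,\qquad
  J(x,\varphi)\coloneqq\operatorname{im}\varphi^\flat\subset M.
\]

\begin{definition}
A pair $(x,\varphi)\in T^\ast\Rep$ is \emph{square-zero} if $\mu(x,\varphi)=0$
and $J(x,\varphi)\subset K(x,\varphi)$. We write $\calN$ for the set of such
pairs.
\end{definition}

For a square-zero pair, any path in the double quiver involving two of the maps
$\varphi_\alpha$ acts by zero. So $\calN$ lies in Lusztig's nilpotent variety,
which is Lagrangian in $T^\ast\Rep$ \cite[\S12]{Lus91}.

\subsection{Universal quiver Grassmannians}

Let $X_e$ be the variety of pairs $(x,A)$, where $x\in\Rep$ and $A\subset V$ is
an $x$-stable graded subspace of dimension vector $e$. It is a vector bundle
over $\prod_i\Gr(e_i,V_i)$, of dimension $\dim\Rep+\langle e,d-e\rangle$. The
projection $\pi_e\colon X_e\to\Rep$ is projective with image $Z_e$. Its fibre
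over $M=(V,x)$ is $\Gr_e(M)$, whose tangent space at $A$ is $\Hom(A,M/A)$.

Let $\calC_e\subset X_e\times\Rep^\ast$ be the zero scheme of the section
$(z,\varphi)\mapsto\varphi\circ d_z\pi_e$ of the pullback of $T^\ast X_e$.
The image of $d\pi_e$ at $(x,A)$ is spanned by the tangent space to the
$G$-orbit of $x$ and by the elements of $\Rep$ preserving $A$. Hence $\calC_e$
is cut out by
\begin{equation}\label{eq:critical}
  \varphi(A)=0,\qquad\varphi(V)\subset A,\qquad\mu(x,\varphi)=0.
\end{equation}
The points of $\calC_e$ over $(x,\varphi)$ are therefore the
subrepresentations of dimension $e$ lying between $J(x,\varphi)$ and
$K(x,\varphi)$. In particular $\calN$ is the union of the images of the proper
maps $\calC_e\to T^\ast\Rep$. It is closed, and it contains the singular
support $\SSupp(\calP_e)$ \cite[Proposition~5.4.4]{KSc}.

\begin{lemma}\label{lem:smooth}
Let $(x,A,\varphi)\in\calC_e$, and put $J=J(x,\varphi)$ and $K=K(x,\varphi)$.
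If $\Hom(A/J,K/A)=0$, then at this point $\calC_e$ is smooth of dimension
$\dim\Rep$ and $\calC_e\to T^\ast\Rep$ is an immersion.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:dictionary}, $\Hom(A/J,K/A)$ is the space of graded linear
maps $h\colon A\to V/A$ which commute with $x$ and satisfy $h\varphi=0$ and
$\varphi h=0$. By \eqref{eq:critical} this is the tangent space to the fibre
of $\calC_e\to T^\ast\Rep$, which gives the immersion.

Now fix $A$. The pairs $(x,\varphi)$ such that $x$ preserves $A$ and $\varphi$
satisfies the first two conditions of \eqref{eq:critical} form a vector space
of dimension $\dim\Rep$. On it, $\mu$ takes values in
$\bigoplus_i\Hom(V_i/A_i,A_i)$, whose dimension is that of
$\prod_i\Gr(e_i,V_i)$. Let $h\colon A\to V/A$ annihilate the image of $d\mu$.
Varying $\varphi$ shows that $h$ commutes with $x$. Varying $x$ on $A$ and on
$V/A$ shows that $\varphi h=0$ and $h\varphi=0$. Thus $h=0$ and $\mu$ is a
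submersion. The result follows by $G$-equivariance.
\end{proof}

\subsection{Strings in the canonical basis}

For a sequence of pairs $(i_1,r_1),\ldots,(i_l,r_l)$, consider the variety of
pairs consisting of $x\in\Rep$ and an $x$-stable flag
$0=V^0\subset\cdots\subset V^l=V$ with
$\dimv V^\nu/V^{\nu-1}=r_\nu\epsilon_{i_\nu}$. The direct image on $\Rep$ of
its constant sheaf $\C$ is the \emph{monomial complex} of this sequence.
\emph{Lusztig sheaves} are the simple perverse sheaves occurring, up to shift,
in monomial complexes. The \emph{$i$-socle} of $(V,x,\varphi)$ is the subspace
of $V_i$ killed by all $x_\alpha$ and $\varphi_\alpha$.

\begin{theorem}[{\cite[Theorem~14.3.2]{Lus93},
\cite[Theorems~5.3.2 and 6.2.2]{KSa}}]\label{thm:strings}
For each Lusztig sheaf $b$ there is an irreducible component
$\Lambda_b$ of $\SSupp(b)$ with the following property. Suppose that a general
point of $\Lambda_b$ is reduced to zero by dividing successively by its
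$i_1$-socle, its $i_2$-socle, \ldots, its $i_l$-socle, and that these have
dimensions $r_1,\ldots,r_l$. Then $b$ occurs in the monomial complex of
$(i_1,r_1),\ldots,(i_l,r_l)$.
\end{theorem}

This expresses that Lusztig sheaves and components of the nilpotent variety
have the same string parameters in the crystal $B(\infty)$. The versions for
tops and for socles are exchanged by passing to dual representations of the
opposite quiver.

\begin{lemma}\label{lem:kernel}
Let $b$ be a simple perverse sheaf occurring in $\calP_e\otimes\C$. Then $b$ is
a Lusztig sheaf, $\Lambda_b$ is an irreducible component of $\calN$, and $b$
occurs in $\calP_k\otimes\C$, where $k=\dimv K(x,\varphi)$ for general
$(x,\varphi)\in\Lambda_b$.
\end{lemma}

\begin{proof}
Order the vertices so that every arrow goes from a later vertex to an earlier
one. Run through them twice, first with multiplicities $e_i$ and then with
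multiplicities $d_i-e_i$. A stable flag of this type is the same as a
subrepresentation of dimension $e$, so the monomial complex is
$\calP_e\otimes\C$ up to shift. Thus $b$ is a Lusztig sheaf. We have
$\Lambda_b\subset\SSupp(\calP_e)\subset\calN$, and $\Lambda_b$ is a component
for dimension reasons.

Remove socles from a general $(x,\varphi)\in\Lambda_b$ in the same order. The
maps $x_\alpha$ go to earlier vertices and the maps $\varphi_\alpha$ to later
ones. So the first round removes the largest $x$-stable subspace killed by
$\varphi$, which is $K(x,\varphi)$. On the quotient $\varphi$ is zero, so the
second round removes everything. Now apply Theorem~\ref{thm:strings}.
\end{proof}

\section{Square-zero covectors and volume forms}\label{sec:covectors}

Fix an irreducible component $\Lambda$ of $\calN$ of dimension $\dim\Rep$. Let
$\Lambda^\circ\subset\Lambda$ be a non-empty smooth $G$-stable open subset
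which meets no other component of $\calN$. We take it so small that $\dimv J$,
$\dimv K$, and the rank of the differential of the projection to $\Rep$ are
constant on it.

\subsection{The distinguished subrepresentation}

\begin{proposition}\label{prop:A}
There exist $(x,\varphi)\in\Lambda^\circ$ and a subrepresentation $A$ of
$M=(V,x)$ lying between $J=J(x,\varphi)$ and $K=K(x,\varphi)$ such that, writing
\[
  B\coloneqq M/A,\qquad N\coloneqq K/A,\qquad I\coloneqq M/K,
\]
the following hold.
\begin{enumerate}
\item\label{A:unique} No other subrepresentation between $J$ and $K$ has the
same dimension vector as $A$.
\item\label{A:hom} $\Hom(A/J,B)=0$ and $\Hom(A,N)=0$.
\item\label{A:ext} $\Ext^1(N,I)=0$ and
$\langle A,N\rangle+\langle N,I\rangle=0$.
\end{enumerate}
\end{proposition}

We first need two facts on the middle subquotient $H\coloneqq K/J$.

\begin{lemma}\label{lem:general}
The point $(x,\varphi)\in\Lambda^\circ$ can be chosen so that $(H,I)$ is a
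general pair of representations. Moreover
$\langle J,H\rangle+\langle H,I\rangle\geq0$.
\end{lemma}

\begin{proof}
Take any point of $\Lambda^\circ$, and fix the graded subspaces
$J\subset K\subset V$ which it defines. Consider the vector space of pairs
$(x,\varphi)$ such that $x$ preserves $J$ and $K$, $\varphi(K)=0$, and
$\varphi(V)\subset J$. On this space $\mu$ takes values in
$\bigoplus_i\Hom(V_i/K_i,J_i)$. Let $\calF$ be the open subset of its zero
locus where $K(x,\varphi)=K$ and $J(x,\varphi)=J$. Then $\calF\subset\calN$.

Split the flag $J\subset K\subset V$ linearly. At a point of $\calF$, the
derivative of $\mu$ with respect to $\varphi$ and to the block $x|_J$ alone is
surjective. Indeed, a graded map $h\colon J\to V/K$ annihilating its image
commutes with $x$ and satisfies $\varphi h=0$. So the image of $h$ is a
subrepresentation of $M/K$ killed by $\varphi$, and it vanishes by
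Lemma~\ref{lem:dictionary}.

It follows that $\calF$ is smooth, and that the map sending a point of $\calF$
to the representations on $K/J$ and $V/K$ is smooth, hence open. Since
$\calF\cap\Lambda^\circ$ is open in $\calF$ and non-empty, the first assertion
follows.

The variety of all flags $J\subset K$ together with an $x$ preserving them has
dimension
\[
  \dim\Rep+\langle J,H\rangle+\langle H,I\rangle+\langle J,I\rangle.
\]
Adding the variables $\varphi$ and imposing the independent equations $\mu=0$
changes this by $-\langle J,I\rangle$. Therefore
$\dim G\cdot\calF\leq\dim\Rep+\langle J,H\rangle+\langle H,I\rangle$. As
$G\cdot\calF$ contains $\Lambda^\circ$, we obtain the inequality.
\end{proof}

\begin{lemma}\label{lem:eta}
For every representation $S$ we have $\hom(J,S)\leq\operatorname{ext}(S,I)$.
If $S$ is a quotient of $H$, then $\langle J,S\rangle+\langle S,I\rangle=0$.
\end{lemma}

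\begin{proof}
The covector $\varphi$ defines an element of $\Ext^1(J,I)^\ast$. By
Lemma~\ref{lem:dictionary} it gives a surjection $\tau^-I\to J$ and an
injection $I\to\tau J$. Using \eqref{eq:AR}, we obtain
\[
  \hom(J,S)\leq\operatorname{ext}(S,I),\qquad
  \hom(S,I)\leq\operatorname{ext}(J,S).
\]
So the additive function $\langle J,-\rangle+\langle-,I\rangle$ is non-positive
on all representations. It is non-negative on $H$ by Lemma~\ref{lem:general},
and hence vanishes on all quotients of $H$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:A}]
Choose $(x,\varphi)$ as in Lemma~\ref{lem:general}, and put
$\theta\coloneqq\langle-,I\rangle$. Since $\theta$ is additive, the
subrepresentations of $H$ on which it is minimal are closed under sums. Let
$H'$ be the largest of them, and let $A$ be its preimage in $K$. Thus $H'=A/J$
and $N=H/H'$. Any subrepresentation of $H$ with the same dimension vector as
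$H'$ minimises $\theta$, and so equals $H'$. This proves (\ref{A:unique}).

All quotients of $H'$ have $\theta\leq0$, while all non-zero subrepresentations
of $N$ have $\theta>0$. Hence $\Hom(H',N)=0$. As $H$ is general, the universal
Grassmannian of subrepresentations of dimension $\dimv H'$ surjects onto the
space of representations of dimension $\dimv H$. Comparing dimensions gives
$\langle H',N\rangle\geq0$, and so
\begin{equation}\label{eq:orth}
  \Hom(H',N)=0,\qquad\langle H',N\rangle=0.
\end{equation}

Next, consider the exact sequence
\[
  \Hom(H',I)\longrightarrow\Ext^1(N,I)\longrightarrow\Ext^1(H,I)
  \longrightarrow\Ext^1(H',I)\longrightarrow0.
\]
By Theorem~\ref{thm:schofield},
\[
  \operatorname{ext}(H',I)\leq\operatorname{ext}(H,I)=-\theta(H')
  =\operatorname{ext}(H',I)-\hom(H',I).
\]
Thus $\Hom(H',I)=0$ and the surjection in the sequence is an isomorphism,
whence $\Ext^1(N,I)=0$. By Lemma~\ref{lem:eta} we get $\Hom(J,N)=0$.

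Now $B$ is an extension of $I$ by $N$, and $A$ is an extension of $H'$ by $J$.
So these vanishings and \eqref{eq:orth} give (\ref{A:hom}). Finally, by
\eqref{eq:orth} and Lemma~\ref{lem:eta},
\[
  \langle A,N\rangle+\langle N,I\rangle
  =\langle H',N\rangle+\langle J,N\rangle+\langle N,I\rangle=0.\qedhere
\]
\end{proof}

\subsection{A determinantal volume form}

Keep the notation of Proposition~\ref{prop:A}, and put $a\coloneqq\dimv A$.

\begin{proposition}\label{prop:form}
There is a section $\Omega\in H^0(X_a,\omega_{X_a})$ which does not vanish at
$(x,A)$.
\end{proposition}

\begin{proof}
Let $\calU$ and $\calQ$ be the universal subrepresentation and quotient on
$X_a$, and put $\ell_i\coloneqq\det\calQ_i\simeq\det\calU_i^\vee$. The variety
$X_a$ is the zero locus of a transverse section of
$\bigoplus_\alpha\calU_{s\alpha}^\vee\otimes\calQ_{t\alpha}$ on
$\Rep\times\prod_i\Gr(a_i,V_i)$. By adjunction,
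\begin{equation}\label{eq:canonical}
  \omega_{X_a}\simeq\bigotimes_i
  \ell_i^{\,-\langle\epsilon_i,B\rangle-\langle A,\epsilon_i\rangle}.
\end{equation}

View $\varphi$ as an element of $\Ext^1(A,B)^\ast$. By
Lemma~\ref{lem:dictionary} it gives an exact sequence
\begin{equation}\label{eq:four}
  0\longrightarrow N\longrightarrow B\xrightarrow{\ \varphi^\sharp\ }\tau A
  \longrightarrow C\longrightarrow0,
\end{equation}
which defines $C$, and $\varphi^\flat\colon\tau^-B\to A$ has image $J$. Write
$A=A'\oplus P$, where $P$ is projective and $A'=\tau^-\tau A$. Applying the
right exact functor $\tau^-$ to \eqref{eq:four}, we find that $J\subset A'$ and
$\tau^-C\simeq A'/J$. So $A/J\simeq\tau^-C\oplus P$, and
Proposition~\ref{prop:A}(\ref{A:hom}) together with \eqref{eq:AR} gives
\begin{equation}\label{eq:vanishings}
  \Ext^1(B,C)=0,\qquad\Hom(A,N)=0,\qquad\Hom(P,B)=0.
\end{equation}

By \eqref{eq:four}, the exponent of $\ell_i$ in \eqref{eq:canonical} equals
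\[
  \langle\epsilon_i,\tau A\rangle-\langle\epsilon_i,B\rangle
  -\langle P,\epsilon_i\rangle
  =\langle\epsilon_i,C\rangle-\langle\epsilon_i,N\rangle
  -\langle P,\epsilon_i\rangle.
\]
If $\langle P,\epsilon_i\rangle\neq0$, then the indecomposable projective at
$i$ is a summand of $P$. In this case $B_i=0$ by \eqref{eq:vanishings}, so
$\ell_i$ is trivial. Consequently
\[
  \omega_{X_a}\simeq
  \bigotimes_i\ell_i^{\,\langle\epsilon_i,C\rangle}\ \otimes\
  \bigotimes_i\ell_i^{\,-\langle\epsilon_i,N\rangle}.
\]
We construct a section of each factor which does not vanish at $(x,A)$.

Put $r=\hom(B,C)$. Choose a linear map $\bigoplus_i\Hom(V_i,C_i)\to\C^r$ which
is an isomorphism on the subspace $\Hom(B,C)$. Together with
$\delta_{\calQ,C}$ from \eqref{eq:delta}, it defines a morphism of vector
bundles
\[
  \bigoplus_i\calQ_i^\vee\otimes C_i\longrightarrow
  \calO^{r}\oplus\bigoplus_\alpha\calQ_{s\alpha}^\vee\otimes C_{t\alpha}.
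\]
This is invertible at $(x,A)$, because $\Ext^1(B,C)=0$. Its determinant is a
section of the first factor.

Put $r'=\operatorname{ext}(A,N)$. Choose $r'$ elements of
$\bigoplus_\alpha\Hom(V_{s\alpha},N_{t\alpha})$ whose restrictions to $A$
represent a basis of $\Ext^1(A,N)$. Together with $\delta_{\calU,N}$, they
define a morphism
\[
  \calO^{r'}\oplus\bigoplus_i\calU_i^\vee\otimes N_i\longrightarrow
  \bigoplus_\alpha\calU_{s\alpha}^\vee\otimes N_{t\alpha}.
\]
This is invertible at $(x,A)$, because $\Hom(A,N)=0$. Its determinant is a
section of the second factor. We take for $\Omega$ the product of the two
determinants.
\end{proof}

\section{Supports of universal quiver Grassmannians}\label{sec:supports}

By the decomposition theorem, $\calP_e$ is a direct sum of shifts of simple
perverse sheaves. In this section we describe them.

\begin{theorem}\label{thm:support}
Let $b$ be a simple perverse sheaf occurring, up to shift, in $\calP_e$. Then
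$b$ is absolutely simple, and there is a dimension vector $a$ such that $b$ is
a summand of $\calP_a$ with support $Z_a$. Over a dense open subset of $Z_a$,
the local system $\calL$ of $b$ is a subvariation of Hodge structures of
$R^m\pi_{a\ast}\Q$, where $m=\dim X_a-\dim Z_a$, and $\calL^{m,0}\neq0$.
\end{theorem}

Until the end of \S\ref{subsec:hodge} we keep $\Lambda$, $(x,\varphi)$ and
$J\subset A\subset K$ as in \S\ref{sec:covectors}, and we put $a=\dimv A$ and
$k=\dimv K$.

\subsection{Microlocal stalks}

Choose a polynomial $f$ on $\Rep$ with $f(x)=0$ and $d_xf=\varphi$, such that
the graph of $df$ is transverse to $\Lambda$ at $(x,\varphi)$. Put
\[
  \Phi(\calP)\coloneqq\bigl(R\Gamma_{\{\re f\geq0\}}\calP\bigr)_x.
\]
If $\calP$ is perverse and $\SSupp(\calP)\subset\calN$, then $\Phi(\calP)$ is
concentrated in degree $0$, and it is non-zero exactly when
$\Lambda\subset\SSupp(\calP)$; see \cite[\S7.5 and \S10.3]{KSc}.

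\begin{lemma}\label{lem:stalk}
Let $U$ be either $A$ or $K$, and put $u=\dimv U$.
\begin{enumerate}
\item Over a neighbourhood of $(x,\varphi)$, the map $\calC_u\to T^\ast\Rep$ is
an isomorphism onto $\Lambda$.
\item The point $(x,U)$ is the only critical point of $f\circ\pi_u$ in
$\pi_u^{-1}(x)$, and it is non-degenerate.
\item In a decomposition of $\calP_u$ into shifted simple perverse sheaves,
exactly one summand $b_u$ has $\Lambda$ in its singular support. It is
unshifted and absolutely simple.
\end{enumerate}
\end{lemma}

\begin{proof}
The only point of $\calC_u$ over $(x,\varphi)$ is $U$, and $\Hom(U/J,K/U)=0$.
This is clear for $U=K$, and follows from Proposition~\ref{prop:A} for $U=A$.
By Lemma~\ref{lem:smooth} and properness, $\calC_u\to T^\ast\Rep$ is a closed
embedding over a neighbourhood of $(x,\varphi)$. Its image is smooth of
dimension $\dim\Rep$ and lies in $\calN$, so it is $\Lambda$. This proves (1).

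The critical scheme of $f\circ\pi_u$ is the preimage in $\calC_u$ of the graph
of $df$, so (2) follows from (1). By proper base change and the Morse lemma,
$\Phi(\calP_u)$ is then one-dimensional and lies in degree $0$. Hence $b_u$ is
unique and unshifted. Its endomorphism algebra is a division algebra acting on
$\Phi(b_u)\simeq\Q$, so it equals $\Q$, and $b_u$ is absolutely simple.
\end{proof}

\subsection{Changing the dimension vector}

\begin{proposition}\label{prop:comparison}
The perverse sheaves $b_k$ and $b_a$ are isomorphic.
\end{proposition}

\begin{proof}
Let $X$ be the smooth variety of triples $(x',A',K')$, where $A'\subset K'$ are
$x'$-stable of dimension vectors $a$ and $k$. Let $p\colon X\to X_k$ and
$q\colon X\to X_a$ be the projections, which are proper. Write $n$, $n_k$ and
$n_a$ for the dimensions of these three varieties. Then
$n-n_k=\langle A,N\rangle$ and $n-n_a=\langle N,I\rangle$, so
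Proposition~\ref{prop:A}(\ref{A:ext}) gives
\begin{equation}\label{eq:middle}
  2n=n_k+n_a.
\end{equation}
At $z=(x,A,K)$ the kernel of $dp$ is $\Hom(A,N)=0$. The kernel of $dq$ is
$\Hom(N,I)$, which has dimension $n-n_a$ because $\Ext^1(N,I)=0$. Thus $p$ is
an immersion and $q$ is a submersion at $z$.

By \eqref{eq:middle}, pullback along $p$ followed by Gysin pushforward along
$q$ is a morphism $\gamma\colon\calP_k\to\calP_a$ of degree zero. It suffices
to show that $\Phi(\gamma)\neq0$. Indeed, by Lemma~\ref{lem:stalk} the
component $b_k\to b_a$ of $\gamma$ is then a non-zero morphism between simple
perverse sheaves.

Write $\rho$ for the pullback of $\re f$ to any of the three varieties. Near
the critical points $p(z)$ and $q(z)$ there are real coordinates in which
$\rho=|v_+|^2-|v_-|^2$, with as many coordinates $v_+$ as coordinates $v_-$.
Consider small discs
\[
  D_+=\{v_-=0\}\subset X_k,\qquad D_-=\{v_+=0\}\subset X_a,
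\]
of real dimensions $n_k$ and $n_a$. If $O$ is a small enough neighbourhood of
$x$, then $D_+\cap\pi_k^{-1}(O)$ is closed in $\pi_k^{-1}(O)$, since $\rho$ is
bounded away from zero near the boundary of $D_+$. Its Thom class $t$ has
degree $n_k$ and is supported in $\{\rho\geq0\}$, so it defines an element of
$\Phi(\calP_k)$. On the other side $D_-\cap\{\rho\geq0\}=\{q(z)\}$, so
restriction to $D_-$ defines a linear form
\[
  \Phi(\calP_a)\longrightarrow H^{n_a}_{\{q(z)\}}(D_-,\Q)\simeq\Q.
\]
We evaluate this form on $q_!p^\ast t$.

The function $\rho$ is non-negative on $D_+$ and non-positive on $D_-$, and on
each disc it vanishes only at the centre. Since $(p,q)$ is injective,
$p^{-1}(D_+)\cap q^{-1}(D_-)=\{z\}$. By properness, over a small neighbourhood
of $q(z)$ the class $p^\ast t$ is therefore supported close to $z$. There $q$
is a submersion, so $q_!$ is integration along the fibres and commutes with
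restriction to $D_-$. Near $z$, the set $\Sigma\coloneqq q^{-1}(D_-)$ is a
manifold of real dimension $n_a+2(n-n_a)=n_k$. The number we want is thus the
local intersection number of $p\colon\Sigma\to X_k$ with $D_+$ at $z$.

Suppose that $0\neq w\in T_z\Sigma$ and that $dp(w)$ is tangent to $D_+$. As
$dp(w)\neq0$, the Hessian of $\rho$ at the critical point $p(z)$ is positive on
it. So $\rho$ takes positive values on a curve in $\Sigma$ tangent to $w$,
contradicting $\rho|_\Sigma\leq0$. The intersection is therefore transverse,
and the number is $\pm1$.
\end{proof}

\subsection{The lowest piece of the Hodge filtration}\label{subsec:hodge}

We use the following results of Saito \cite[Th\'eor\`eme~5.3.1]{Sai}. Let
$\pi\colon X\to\Rep$ be a projective morphism, with $X$ smooth of dimension
$n$. Regard $\omega_X$ as a right $\mathcal{D}$-module whose filtration jumps
in degree $-n$. Then the filtered direct image $\pi_+(\omega_X,F)$ is strict.
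Its cohomology $\calH$ in degree zero underlies a polarisable pure Hodge
module, with perverse sheaf ${}^pH^0(R\pi_\ast\Q[n])$.

Strictness implies that $F_{-n}\calH=\pi_\ast\omega_X$ and $F_{-n-1}\calH=0$.
It also gives Laumon's formula (\cite{Lau}; see \cite[\S2]{PS})
\begin{equation}\label{eq:laumon}
  \operatorname{gr}^F\calH\simeq
  R^0\varpi_\ast(\omega_X\otimes\mathcal{K}^\bullet)
\end{equation}
for the associated graded sheaf on $T^\ast\Rep$. Here
$\varpi\colon X\times\Rep^\ast\to T^\ast\Rep$ is induced by $\pi$, and
$\mathcal{K}^\bullet$ is the Koszul complex, in degrees $\leq0$, of the section
$(z,\varphi)\mapsto\varphi\circ d_z\pi$. The inclusion of the lowest graded
piece $\pi_\ast\omega_X$ is induced by $\calO\to\mathcal{K}^\bullet$.

\begin{proposition}\label{prop:hodge}
The support of $b_a$ is $Z_a$. Its local system $\calL$ is a subvariation of
$R^m\pi_{a\ast}\Q$, where $m=\dim X_a-\dim Z_a$, and $\calL^{m,0}\neq0$.
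\end{proposition}

\begin{proof}
Take $\pi=\pi_a$. By the decomposition by strict support and the theorem of
the fixed part, the endomorphism algebra of ${}^pH^0(\calP_a)$ carries a Hodge
structure of weight zero compatible with the product. The projector onto $b_a$
is a central idempotent, since $b_a$ has multiplicity one. The Deligne torus is
connected and acts by algebra automorphisms, so it fixes this idempotent, which
therefore has type $(0,0)$. We obtain a decomposition of Hodge modules
\[
  \calH=\calM\oplus\calM',
\]
where $\calM$ has perverse sheaf $b_a$. By Lemma~\ref{lem:stalk}(3) and the
choice of $\Lambda^\circ$, the characteristic variety of $\calM'$ does not
contain $(x,\varphi)$. In other words, $\operatorname{gr}^F\calM'$ vanishes
near this point.

Let $\Omega$ be as in Proposition~\ref{prop:form}, viewed as a section of
$F_{-n}\calH$ and hence of $\operatorname{gr}^F\calH$. By
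Lemma~\ref{lem:stalk}(1), over a neighbourhood of $(x,\varphi)$ the scheme
$\calC_a$ has the expected codimension $n$ and is embedded by $\varpi$. So
$\mathcal{K}^\bullet$ resolves $\calO_{\calC_a}$ there, and \eqref{eq:laumon}
identifies the germ of $\Omega$ at $(x,\varphi)$ with the germ of its pullback
to $\calC_a$ at $(x,A,\varphi)$. This germ is non-zero. It follows that the
component $\Omega_\calM$ of $\Omega$ in $F_{-n}\calM$ is non-zero.

Now $\Omega_\calM$ is a non-zero section of the line bundle $\omega_{X_a}$ on
the irreducible variety $X_a$. It remains non-zero over every non-empty open
subset of $Z_a$, so the support of $\calM$ is $Z_a$. Over a smooth dense open
subset $Z^\circ\subset Z_a$ above which $\pi_a$ is smooth, $\calH$ is the
variation of Hodge structures $R^m\pi_{a\ast}\Q$, and $F_{-n}\calH$ is the
tensor product of its $(m,0)$-part with $\omega_{Z^\circ}$. Hence
$\calL^{m,0}\neq0$.
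\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $b'$ be a simple summand of $b\otimes\C$. By Lemma~\ref{lem:kernel} we may
apply the preceding results to $\Lambda=\Lambda_{b'}$. The same lemma shows
that $b'$ occurs in $\calP_k\otimes\C$. Since $\Lambda\subset\SSupp(b')$,
Lemma~\ref{lem:stalk}(3) gives $b'\simeq b_k\otimes\C$. Thus
$\Hom(b,b_k)\neq0$, and $b\simeq b_k$ is absolutely simple. We conclude by
Propositions~\ref{prop:comparison} and~\ref{prop:hodge}.
\end{proof}

\section{Algebraic cycles on general quiver Grassmannians}\label{sec:cycles}

To pass from sheaves to cycles, we use that the fibre products of universal
Grassmannians are paved by affine spaces. This method is familiar from
\cite{Voi} and from motivic Springer theory \cite{ES}.

\subsection{Decomposing the diagonal}

\begin{lemma}\label{lem:paving}
For all $a$ and $e$, the variety $X_a\times_\Rep X_e$ has no odd Borel--Moore
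homology, and its cycle map is an isomorphism.
\end{lemma}

\begin{proof}
The group $G$ has finitely many orbits on pairs $(A,A')$ of graded subspaces,
indexed by $\dimv(A\cap A')$. Over each orbit the fibre product is a vector
bundle. Each orbit is an iterated affine bundle over the variety of flags
$A\cap A'\subset A\subset A+A'$. Taking preimages of Schubert cells, we obtain
an affine paving, which implies the claim \cite[Example~19.1.11]{Ful}.
\end{proof}

\begin{proposition}\label{prop:diagonal}
Given $e$, there are a smooth dense open subset $Z^\circ\subset Z_e$, finitely
many dimension vectors $a_\nu$ with $Z_{a_\nu}=Z_e$, and integers $c_\nu$, with
the following properties. For $M\in Z^\circ$, the varieties $Y=\Gr_e(M)$ and
$Y_\nu=\Gr_{a_\nu}(M)$ are smooth, say of dimensions $n$ and $m_\nu$. There are
correspondences
\[
  f_\nu\in\CH_{m_\nu+c_\nu}(Y\times Y_\nu)_\Q,\qquad
  g_\nu\in\CH_{n-c_\nu}(Y_\nu\times Y)_\Q
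\]
such that
\begin{enumerate}
\item the diagonal is equal to $\sum_\nu g_\nu\circ f_\nu$ in
$\CH_n(Y\times Y)_\Q$;
\item the image of $f_\nu$ in cohomology is the fibre at $M$ of an irreducible
local system $\calL_\nu\subset R^{m_\nu}\pi_{a_\nu\ast}\Q$ on $Z^\circ$, which
is a subvariation with $\calL_\nu^{m_\nu,0}\neq0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\mathcal{R}_e=R\pi_{e\ast}\Q$. There are isomorphisms
\[
  \Hom(\mathcal{R}_a,\mathcal{R}_e[j])\simeq
  H^{\mathsf{BM}}_{2\dim X_e-j}(X_a\times_\Rep X_e,\Q)
\]
under which composition is convolution \cite[\S8.6]{CG}, and convolution is
compatible with the composition of relative Chow correspondences \cite{CH}. By
Lemma~\ref{lem:paving} these groups vanish for odd $j$, and they coincide with
the groups of relative Chow correspondences for even $j$.

Decompose $\mathcal{R}_e$ into shifts of simple perverse sheaves $b_\nu$, and
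let $a_\nu$ be attached to $b_\nu$ by Theorem~\ref{thm:support}. The $\nu$th
summand is also a summand of a shift of $\mathcal{R}_{a_\nu}$, and the shift is
even by the previous paragraph. We obtain morphisms
\[
  \mathcal{R}_e\xrightarrow{\ f_\nu\ }\mathcal{R}_{a_\nu}[-2c_\nu]
  \xrightarrow{\ g_\nu\ }\mathcal{R}_e,
\]
each being the projection onto this summand followed by its inclusion. They
satisfy $\sum_\nu g_\nu f_\nu=\mathrm{id}$, and this is also an identity of
relative Chow correspondences.

The set $Z_{a_\nu}$ is the support of $b_\nu$, so it lies in $Z_e$. Choose
$Z^\circ$ disjoint from all $Z_{a_\nu}\neq Z_e$. The corresponding terms vanish
over $Z^\circ$, and we discard them. Shrink $Z^\circ$ so that it is smooth, the
maps $\pi_e$ and $\pi_{a_\nu}$ are smooth over it, and cycles representing the
$f_\nu$ and $g_\nu$ are flat over it. Restriction to the fibre over $M$ then
commutes with composition, and gives the result.
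\end{proof}

In cohomology, the proposition yields isomorphisms of Hodge structures
\begin{equation}\label{eq:cohomology}
  H^k(Y,\Q)\simeq\bigoplus_{m_\nu+2c_\nu=k}\calL_{\nu,M}(-c_\nu).
\end{equation}

\subsection{Coniveau}

\begin{lemma}\label{lem:verygeneral}
Let $\calL$ be a polarisable variation of rational Hodge structures of weight
$m$ on a smooth irreducible variety. Suppose that its local system is
irreducible and that $\calL^{m,0}\neq0$. Then, at a very general point, every
non-zero Hodge substructure of the fibre has a non-zero $(m,0)$-part.
\end{lemma}

\begin{proof}
At a very general point, every Hodge class of $\mathsf{End}(\calL)$ remains a
Hodge class under all parallel transports. Indeed, the exceptional set is a
countable union of proper Hodge loci, and these are algebraic by \cite{CDK}.
Let $W$ be a Hodge substructure of such a fibre, and apply this to the
orthogonal projector onto $W$. We find that all monodromy translates of $W$ are
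Hodge substructures with the same Hodge numbers as $W$. If $W\neq0$, they span
the fibre by irreducibility, so $W^{m,0}\neq0$.
\end{proof}

\begin{theorem}\label{thm:GHC}
Let $M\in Z_e$ be very general and $Y=\Gr_e(M)$. Let $W\subset H^k(Y,\Q)$ be a
Hodge substructure with $W^{p,q}=0$ unless $p,q\geq\kappa$. Then $W$ vanishes
on the complement of a closed subvariety of codimension at least $\kappa$.
\end{theorem}

\begin{proof}
Suppose that $c_\nu<\kappa$. The Hodge substructure
$f_\nu(W)\subset\calL_{\nu,M}$ has no $(m_\nu,0)$-part, since this part would
come from $W^{m_\nu+c_\nu,c_\nu}=0$. By Lemma~\ref{lem:verygeneral} we have
$f_\nu(W)=0$. Proposition~\ref{prop:diagonal}(1) now shows that $W$ lies in the
sum of the images of the $g_\nu$ with $c_\nu\geq\kappa$. The image of $g_\nu$
vanishes away from the projection to $Y$ of a cycle of dimension $n-c_\nu$, and
the result follows.
\end{proof}

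\subsection{Chow groups}

\begin{theorem}\label{thm:Bloch}
Let $M\in Z_e$ be general and $Y=\Gr_e(M)$. Suppose that $H^{p,q}(Y)=0$
whenever $p\neq q$ and $p<\kappa$. Then the cycle map
$\CH_i(Y)_\Q\to H_{2i}(Y,\Q)$ is injective for $i<\kappa$.
\end{theorem}

\begin{proof}
Let $\xi\in\CH_i(Y)_\Q$ be homologically trivial, with $i<\kappa$. By
Proposition~\ref{prop:diagonal}(1) it suffices to show that each cycle
$f_\nu(\xi)$ vanishes. This is a homologically trivial cycle on $Y_\nu$ of
dimension $i-(n-m_\nu-c_\nu)$.

If $m_\nu=0$, then $Y_\nu$ is finite and its cycle map is injective. If
$m_\nu>0$, then $H^{m_\nu+c_\nu,c_\nu}(Y)\neq0$ by \eqref{eq:cohomology}. Serre
duality gives $H^{n-m_\nu-c_\nu,\,n-c_\nu}(Y)\neq0$, so
$n-m_\nu-c_\nu\geq\kappa>i$ by hypothesis. Thus $f_\nu(\xi)$ has negative
dimension, and it is zero.
\end{proof}

\end{document}
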